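\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\dbar}{\overline\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dom}{Dom}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Hearing the type of a domain in $\C^n$]{Hearing the type of a domain in $\C^n$\\ with the $\dbar$-Neumann Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Kac \cite{Kac} asked how much of the shape of a domain is determined by the spectrum of its Laplacian. The spectrum of the $\dbar$-Neumann Laplacian $\square_q$ on $(0,q)$-forms records a good deal of complex geometry. Its positivity characterizes pseudoconvexity \cite{Fu10}. Its discreteness characterizes the absence of $q$-dimensional varieties in the boundary of a convex domain \cite{FSt}, and property $(P)$ for smooth pseudoconvex Hartogs domains in $\C^2$ \cite{CF}.

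Let $\NN_q(\lambda)$ be the dimension of the spectral subspace of $\square_q$ for $[0,\lambda]$. Fu \cite{Fu08} proved that a smooth bounded pseudoconvex domain in $\C^2$ is of finite type exactly when $\NN_1$ grows at most polynomially; see \cite{FJ} for a version on complex surfaces. In $\C^n$ he showed that polynomial growth forces finite $D_{n-1}$-type. That condition involves only complex hypersurfaces, and for $n\ge3$ it is much weaker than finite type.

We extend Fu's theorem to every dimension and every degree, and we find the optimal bounds for the growth exponent
\[
a_q=\limsup_{\lambda\to\infty}\frac{\log\NN_q(\lambda)}{\log\lambda}.
\]

\begin{theorem}\label{main}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\C^n$ and let $1\le q\le n-1$. Then $b\Omega$ is of finite $D_q$-type if and only if $\NN_q(\lambda)$ has at most polynomial growth. More precisely, if $T_q$ is the order of contact defined below, then
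\begin{equation}\label{range}
\max\Big\{n,\ \frac{T_q+2}4\Big\}\le a_q\le\max\Big\{n,\ q-\frac12+\frac{(n-q)T_q}2\Big\}.
\end{equation}
For every $n$, $q$ and every integer $m\ge2$, each of the two bounds is attained by a domain with $T_q=D_q=2m$.
\end{theorem}

Here $D_q$ is the supremum over $b\Omega$ of Catlin's $q$-type \cite{Ca87}, the maximal order of contact with $q$-dimensional varieties. In particular $D_1$ is the type of D'Angelo \cite{DA82}; see \cite{BN} for the comparison with his $q$-type when $q>1$. The number $T_q$ measures contact with families of manifolds, as in \cite{Ca83}. A \emph{$q$-cell of size $\tau$ and center $p$} is a map
\[
\Phi(\zeta)=p+\tau U(\zeta,g(\zeta)),\qquad \zeta\in\C^q,\ |\zeta|<1,
\]
where $U$ is unitary, $g$ is holomorphic with values in $\C^{n-q}$, and $|g(\zeta)|\le|\zeta|^2$. Let $r$ be a defining function of $\Omega$. Then $T_q$ is the supremum of all $T$ for which there are $q$-cells of arbitrarily small size $\tau$ with $|r\circ\Phi|\le\tau^T$. Clearly $2\le T_{q+1}\le T_q\le\infty$.

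A subelliptic estimate of order $\eps$ is the inequality $\|u\|_\eps^2\le C(\|\dbar u\|^2+\|\dbar^*u\|^2)$ on $\dom\dbar\cap\dom\dbar^*$. We use two theorems of Catlin. Such an estimate for $(0,q)$-forms implies $\eps\le1/T_q$ \cite{Ca83}. It holds for some $\eps>0$ if and only if $D_q<\infty$, and then $\eps\le 1/D_q$ \cite{Ca87}.

The upper bound in \eqref{range} rests on a converse to the first of these theorems.

\begin{theorem}\label{sub}
Let $\Omega$ and $q$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item A subelliptic estimate for $(0,q)$-forms holds for every order $\eps<1/T_q$. Thus $1/T_q$ is the supremum of the orders of subellipticity, and $D_q\le T_q$.
\item Suppose that through each $z_0\in b\Omega$ there is a complex $(n-q+1)$-plane, transversal to $b\Omega$, whose intersection with $b\Omega$ has D'Angelo type at most $\Delta$ at $z_0$. Then $T_q\le2(\Delta/2)^{n-q}$. In particular $T_1\le2(D_1/2)^{n-1}$.
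\end{enumerate}
\end{theorem}

Catlin's lower bound for the order of subellipticity is exponentially small in the type. A polynomial bound, in terms of multiplicities, was conjectured by D'Angelo \cite[p.~205]{DA93}. Dall'Ara and Mongodi \cite{DM} survey this problem and determine the sharp order for a class of special domains of dimension at most five. Theorem~\ref{sub} says nothing about the endpoint $\eps=1/T_q$; the supremum of the orders need not be attained \cite[Theorem~7.2]{CD}.

Subellipticity yields polynomial growth at once, through the Sobolev embedding (see \cite{Sa} for recent bounds of this kind), but with an exponent that is far from optimal. The sharp form of the sufficiency is as follows.

\begin{theorem}\label{upper}
If $T_q<\infty$, then $a_q\le\max\{n,\ q-\frac12+\frac12(n-q)T_q\}$.
\end{theorem}

For strictly pseudoconvex domains $a_q=n$, by M\'etivier's asymptotic formula \cite{Me}. For a domain of type $2m\ge4$ in $\C^2$ we have $T_1=2m$, and Theorem~\ref{upper} lowers Fu's exponent $m+1$ to the optimal $m+\frac12$. In $\C^n$ it gives $a_1\le\max\{n,\frac12+(n-1)(D_1/2)^{n-1}\}$.

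The main step, in Section~\ref{balls}, is a statement about arbitrary pseudoconvex domains. Starting from a Bergman space, we take Wronskians repeatedly. The resulting K\"ahler metrics increase and obey a common polynomial bound, so at each point the sequence nearly stalls for many steps. A stall produces coordinates in which all Bergman functions have controlled jets. Skoda's division theorem \cite{Sk} turns these jets into a holomorphic ball inside the domain. The Wronskian of a Bergman basis goes back to Kobayashi \cite{Kb}, and iterated Jacobians to Kohn's algorithm \cite{Ko}. Section~\ref{weights} builds Catlin-type weights from the balls. Part (2) of Theorem~\ref{sub} uses D'Angelo's ideals, much as Edigarian \cite{Ed} does in estimating the Kobayashi metric. Section~\ref{count} combines the weights with an adaptation of Berndtsson's eigenvalue estimate for semipositive line bundles \cite{Be}.

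The sharp form of the necessity is the following.

\begin{theorem}\label{lower}
For every smooth bounded pseudoconvex domain, $a_q\ge\max\{n,(T_q+2)/4\}$. In particular, if $\NN_q(\lambda)=O(\lambda^a)$, then $D_q\le4a-2$.
\end{theorem}

We prove this in Section~\ref{hear}. A cell of size $\tau$ within distance $\delta$ of $b\Omega$ can be slid along the boundary through a distance $\sqrt\delta/\tau$. The scale $\sqrt\delta$ occurs in \cite{FS,Fu08}, and our computation is a quantitative form of the closedness of D'Angelo's one-form \cite{BS}. We then integrate closed forms over the cells, as in \cite{Ca83}, and count eigenvalues by finite propagation speed \cite{CGT}. The extremal examples are in Section~\ref{examples}.

Throughout, $c$ and $C$ are positive constants that may change from line to line, and $\kappa$ is a small positive number on which they may depend.

\section{Preliminaries}

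We take $r$ to be the signed distance to $b\Omega$ near $b\Omega$. Let $d$ be the distance to $b\Omega$ and $\pi$ the nearest point projection. We write $H_\psi$ for the complex Hessian of $\psi$, and $\tr_qH$ for the sum of the $q$ smallest eigenvalues of a Hermitian form $H$. The function $\tr_q$ is monotone and superadditive. For a $(0,q)$-form $u$,
\[
H(u,u):=\sideset{}{'}\sum_K\sum_{j,k}H_{j\bar k}u_{jK}\ov{u_{kK}}\ge(\tr_qH)|u|^2 .
\]
Let $\ell_q$ be $\tr_q$ of the Levi form of $b\Omega$. We extend it as $\ell_q\circ\pi$ to a collar of $b\Omega$ and by zero to the rest of $\Omega$.

Put $Q(u)=\|\dbar u\|^2+\|\dbar^*u\|^2$, so that $\|u\|^2\lesssim Q(u)$ by H\"ormander's estimate. Smooth forms are dense in $\dom Q$. For such forms and $0\le a\in C^2(\ov\Omega)$, the twisted Kohn--Morrey formula \cite[Chapter~2]{St10} reads
\begin{multline}\label{KM}
\int_\Omega a\big(|\dbar u|^2+|\dbar^*u|^2\big)=\int_\Omega a|\ov\nabla u|^2+\int_{b\Omega}\frac{aH_r(u,u)}{|\nabla r|}\\
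-\int_\Omega H_a(u,u)+2\Re(\partial a\lrcorner u,\dbar^*u).
\end{multline}
Here $\ov\nabla u$ collects all $\partial u_J/\partial\bar z_j$, and $\dbar^*(au)=a\dbar^*u-\partial a\lrcorner u$. In particular $\|\ov\nabla u\|^2\le Q(u)$.

\begin{lemma}\label{wt}
Let $\psi\in C^2(\ov\Omega)$ have oscillation at most $A$. Suppose $\tr_qH_\psi\ge V-B$, where $V\ge0$ is a function and $B\ge0$ is a constant. Then $\int V|u|^2\le e\,(AQ(u)+B\|u\|^2)$ on $\dom Q$.
\end{lemma}

\begin{proof}
Take $b=(\psi-\max\psi)/A$ and $a=1-e^b$ in \eqref{KM}. The Schwarz inequality gives $\int e^bH_b(u,u)\le Q(u)$, and $e^{-1}\le e^b\le1$.
\end{proof}

For $z\in\ov\Omega$ near $b\Omega$, let $X'$ be the complex tangential part of a vector $X$ at $\pi(z)$. Since $\partial r(z)=\partial r(\pi(z))$,
\begin{equation}\label{levi}
H_r(z)(X)\ge H_r(\pi(z))(X')-C|X||\partial r(X)|-C|r||X|^2 .
\end{equation}
The function $\theta_\delta=-\log(1-r/\delta)\le0$ has Hessian $H_r/(\delta-r)+|\partial r|^2/(\delta-r)^2$. By \eqref{levi} and the Schwarz inequality, for small $\delta>0$,
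\begin{equation}\label{theta}
\tr_qH_{\theta_\delta}\ge\frac{\ell_q}{\delta+d}-C\quad\text{on }\ov\Omega .
\end{equation}

The restriction of a cell of size $\tau$ to $|\zeta|<c$ is, after rescaling, a cell of size $c\tau$. On $|\zeta|\le3/4$ all derivatives of a cell are $O(\tau)$.

\begin{lemma}\label{cells}
\begin{enumerate}
\item If $T<T_q$ and $k\ge0$, there are $q$-cells of arbitrarily small size $\tau$ with $\|r\circ\Phi\|_{C^k(|\zeta|\le1/2)}\le\tau^T$.
\item If a cell $\Phi$ lies in $\Omega$, then $|r\circ\Phi|\le Cd(\Phi(0))^{1-\kappa}$ on $|\zeta|\le1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $v=-r\circ\Phi$ are bounded in $C^\infty(|\zeta|\le3/4)$. By interpolation, $\|v\|_{C^k}\le C\|v\|_{L^1}^{1-\kappa}$ on a fixed smaller ball. This proves (1). In (2) we have $v>0$, and $\Delta v\le C|\nabla v|+Cv$ by \eqref{levi}. The weak Harnack inequality \cite[Theorem~8.18]{GT} gives $\int_{|\zeta|<1/4}v\le Cv(0)$ (compare the disc mean estimate of \cite{Ed}), and we interpolate again.
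\end{proof}

\section{Iterated Wronskians and holomorphic balls}\label{balls}

Let $B^n$ be the unit ball of $\C^n$, $n\ge2$. For an open set $D$, let $d_D$ be the distance to $bD$ and $D_\delta=\{z\in D: d_D(z)>\delta\}$.

\begin{proposition}\label{ball}
Given $\kappa>0$, there are $C$ and $\delta_0$, depending only on $n$ and $\kappa$, with the following property. Let $D\subset B^n$ be open and pseudoconvex, and let $0<\delta<\delta_0$. Then there is a smooth plurisubharmonic function $\psi$ on $D$ such that
\begin{enumerate}
\item $0\le\psi\le C\log(1/\delta)$ on $D_\delta$;
\item for each $p\in D_\delta$ there is a holomorphic map $\Phi\colon B^n\to D$ with $\Phi(0)=p$ and $H_\psi(p)(\Phi'(0)v)\ge\delta^\kappa|v|^2$ for all $v\in\C^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix integers $L$ and $J$ with $(2n+2)/(L+1)<\kappa/4$ and $J>4n(n+2)^L$. A third integer $P$ is fixed in Step 1. All constants depend only on $n,L,J,P$.

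\emph{Step 1: the iteration.} Let $\mathcal A$ be the space of holomorphic functions on $D$ with $\|h\|_{\mathcal A}^2=\int|h|^2d_D^{2n}<\infty$. Let $e\colon D\to\ell^2$ be the holomorphic map whose components are an orthonormal basis of $\mathcal A$. The mean value and Cauchy inequalities give $|\partial^\alpha e|\le C_\alpha\delta^{-2n-|\alpha|}$ on $D_\delta$. Define maps into Hilbert spaces by
\[
f_0=\Big(1,\ z,\ \big(\delta^{2n+2|\alpha|}\partial^\alpha e\big)_{|\alpha|\le P}\Big),\qquad f_{i+1}=f_i\otimes W(f_i),
\]
where $W(f)=f\wedge\partial_1f\wedge\dots\wedge\partial_nf$. Put $\psi_i=\log|f_i|^2$ and $m_i=\det H_{\psi_i}$. Recall that $|f_i|^2H_{\psi_i}(X)$ is the squared length of the component of $\partial_Xf_i$ orthogonal to $f_i$. Hence
\begin{equation}\label{rec}
|f_{i+1}|^2=|f_i|^{2(n+2)}m_i .
\end{equation}
Since $\log|W(f_i)|^2$ is plurisubharmonic, $H_{\psi_{i+1}}\ge H_{\psi_i}$. The components $(1,z)$ of $f_0$ give $H_{\psi_0}(X)\ge|f_0|^{-4}|X|^2$. So all $\psi_i$ are smooth and strictly plurisubharmonic on $D$.

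Now work on $D_\delta$, with $i\le JL$. We have $1\le|f_0|\le C$ and $|\partial^\beta f_0|\le C_\beta\delta^{-|\beta|}$. Thus $m_i\ge m_0\ge c$, and $|f_i|\ge c$ by \eqref{rec}. Each $f_i$ is a fixed multilinear expression in $f_0$ and its derivatives, so $|f_i|\le C\delta^{-N}$ with $N=N(n,JL)$. By construction,
\[
\partial_af_0=A_af_0+\eta_a ,
\]
where $A_a$ is a constant operator of norm at most $C\delta^{-2}$, and $\eta_a$ comes from the components with $|\alpha|=P$, so that $|\partial^\beta\eta_a|\le C_\beta\delta^{P-1-|\beta|}$. The Leibniz rule now gives
\[
\partial_af_i=A_{a,i}f_i+O(\delta^{P-N'}),\qquad N'=N'(n,JL).
\]
Here $A_{a,i}$ is the derivation induced by $A_a$ on the target of $f_i$, and its norm is at most $C\delta^{-2}$. Fix $P\ge N'$. Then $|\partial_af_i|\le C\delta^{-2}|f_i|$, and therefore
\begin{equation}\label{mono}
c\le m_0\le m_1\le\dots\le m_{JL}\le C\delta^{-4n}\quad\text{on }D_\delta .
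\end{equation}
It is essential that the exponent $4n$ does not depend on $J$ or $L$. We set $\psi=\psi_{JL}+C$, which satisfies (1).

\emph{Step 2: coordinates.} Fix $p\in D_\delta$. By \eqref{mono} there is $j\le(J-1)L$ with
\begin{equation}\label{stall}
m_{j+L}(p)\le\Lambda m_j(p),\qquad \Lambda=C\delta^{-4n/J}.
\end{equation}
Let $\mathcal B_i$ be the set of functions $\langle f_i,v\rangle$ with $|v|\le1$. Every $s\in\mathcal B_i$ satisfies $|s|\le|f_i|$. Write $W(s_0,\dots,s_n)$ for the determinant with rows $(s_k,\partial_1s_k,\dots,\partial_ns_k)$. Since $|v_0\wedge\dots\wedge v_n|\le\prod|v_k|$,
\begin{equation}\label{closed}
s,s_0,\dots,s_n\in\mathcal B_i\ \Longrightarrow\ s\,W(s_0,\dots,s_n)\in\mathcal B_{i+1}.
\end{equation}
Write $f_j=f_0\otimes f'$ and put $b_j=\langle f',f'(p)\rangle/|f'(p)|$. Then $b_jh\in\mathcal B_j$ for all $h\in\mathcal B_0$, including $h=1$. Also $b_j(p)=|f_j(p)|/|f_0(p)|$. Let $v_1,\dots,v_n$ be an orthonormal basis of the span of the components of $\partial_1f_j(p),\dots,\partial_nf_j(p)$ orthogonal to $f_j(p)$. Set $y_a=\langle f_j,v_a\rangle/b_j$. Then $y(p)=0$ and
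\begin{equation}\label{dy}
|y'(p)X|^2=|f_0(p)|^2H_{\psi_j}(p)(X).
\end{equation}
So $y$ is a coordinate system at $p$, and $|\det y'(p)|^2\ge m_j(p)$.

\emph{Step 3: jets.} Define germs at $p$ by $b_{i+1}=b_i^{n+2}\det y'$ for $i\ge j$. For any holomorphic germ $u$,
\begin{align*}
b_{i+1}u&=(b_iu)\,W(b_i,b_iy_1,\dots,b_iy_n),\\
b_{i+1}\frac{\partial u}{\partial y_a}&=b_i\,W(b_i,b_iy_1,\dots,b_iu,\dots,b_iy_n),
\end{align*}
where $b_iu$ replaces $b_iy_a$ in the second line. By \eqref{closed} and induction, $b_i$, $b_iy_a$ and $b_i\partial_y^\alpha h$ are germs of elements of $\mathcal B_i$ whenever $h\in\mathcal B_0$ and $|\alpha|\le i-j$. Put $\beta_i=|f_i(p)|^2/|b_i(p)|^2$. Then $\beta_j\le C$. By \eqref{rec} and \eqref{stall}, $\beta_{i+1}\le\Lambda\beta_i^{n+2}$ for $j\le i<j+L$. By the choice of $J$, $\beta_{j+L}\le C\Lambda^{(n+2)^L}\le\delta^{-1}$ for small $\delta$. Hence $|\partial_y^\alpha h(p)|\le\delta^{-1}$ for $h\in\mathcal B_0$ and $|\alpha|\le L$. In particular,
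\begin{equation}\label{jets}
|\partial^\alpha_yz_a(p)|\le\delta^{-1},\qquad|\partial_y^\alpha h(p)|\le\delta^{-2n-1}\|h\|_{\mathcal A}\qquad(h\in\mathcal A,\ |\alpha|\le L).
\end{equation}

\emph{Step 4: division.} Let $\Phi_0$ be the Taylor polynomial of degree $L$ of the inverse map $y\mapsto z(y)$. Suppose $z^0=\Phi_0(t_0v)\in bD$, where $|v|=1$ and $0<t_0<1$. Apply Skoda's theorem \cite[Th\'eor\`eme~1]{Sk} to the generators $z_a-z^0_a$, with $\alpha=n/(n-1)$ and the plurisubharmonic weight $-2n\log d_D$. It gives holomorphic $h_a$ with $\sum h_a(z)(z_a-z_a^0)=1$ and
\[
\int_D\frac{\sum|h_a|^2d_D^{2n}}{|z-z^0|^{2n}}\le n\int_D\frac{d_D^{2n}}{|z-z^0|^{2n+2}}\le n\int_D|z-z^0|^{-2}\le C .
\]
Thus $\|h_a\|_{\mathcal A}\le C$. Write $\Phi_0(tv)-z^0=(t-t_0)R(t)$. The polynomial map $R$ has coefficients $O(\delta^{-1})$, and near $t=0$,
\[
\sum_ah_a(\Phi_0(tv))R_a(t)=\frac1{t-t_0}.
\]
The functions $h_a(\Phi_0(y))$ and $h_a(z(y))$ have the same $L$-jet at $0$. Comparing coefficients of $t^L$ and using \eqref{jets}, we obtain $t_0^{-L-1}\le C\delta^{-2n-2}$. So $t_0>\delta^{\kappa/4}$ for small $\delta$. Therefore $\Phi(y)=\Phi_0(\delta^{\kappa/3}y)$ maps $B^n$ into $D$. Since $\Phi_0'(0)=y'(p)^{-1}$ and $H_\psi\ge H_{\psi_j}$, (2) follows from \eqref{dy}.
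\end{proof}

\section{Weight functions and subelliptic estimates}\label{weights}

\begin{proposition}\label{catlin}
Let $T>T_q$. For all small $\delta>0$ there is $\psi_\delta\in C^2(\ov\Omega)$ with $0\le\psi_\delta\le1$, $\tr_qH_{\psi_\delta}\ge0$ on $\Omega$, and $\tr_qH_{\psi_\delta}\ge c\delta^{-2/T}$ on $\{d\le\delta\}$. Consequently,
\begin{equation}\label{strip}
\int_{\{d<\delta\}}|u|^2\le C\delta^{2/T}Q(u),\qquad u\in\dom Q .
\end{equation}
\end{proposition}

\begin{proof}
Put $\tau=\delta^{1/T}$ and choose $\kappa$ with $(1-\kappa)/(T^{-1}+2\kappa)>T_q$. Let $A$ be a constant depending only on $n$, to be fixed below. Let $z_0\in b\Omega$ have outer unit normal $\nu$. Apply Proposition~\ref{ball} to $D=B^n\cap\tau^{-1}(\Omega-z_0)$. For $z\in\ov\Omega\cap B(z_0,\tau/2)$, the point $p(z)=(z-z_0-4\delta\nu)/\tau$ lies in $D_\delta$.

We claim that, for small $\delta$ and $d(z)\le A\delta$, the $q$-th smallest eigenvalue of $H_\psi(p(z))$ is at least $\delta^{-\kappa}$. Otherwise $H_\psi(p(z))\le\delta^{-\kappa}I$ on a $q$-plane. Restrict $\Phi$ to the preimage of this plane under $\Phi'(0)$. We get a holomorphic map $B^q\to D\subset B^n$ whose derivative at $0$ has all singular values at least $\delta^\kappa$. By the Cauchy estimates and the inverse function theorem, its image contains a $q$-cell of size $c\delta^{2\kappa}$ centered at $p(z)$. So $\Omega$ contains a $q$-cell of size $c\tau\delta^{2\kappa}$ whose center is within $(A+4)\delta$ of $b\Omega$. By Lemma~\ref{cells}(2), $|r|\le C\delta^{1-\kappa}$ on a cell of comparable size. For small $\delta$ this contradicts the choice of $\kappa$.

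Thus $\phi(z)=\psi(p(z))/(C\log(1/\delta))$ is plurisubharmonic on $\ov\Omega\cap B(z_0,\tau/2)$, takes values in $[0,1]$, and satisfies $\tr_qH_\phi\ge\delta^{-\kappa/2}\tau^{-2}$ where $d\le A\delta$.

Let $\{z_k\}$ be a maximal $\tau/8$-separated subset of $b\Omega$, and let $\phi_k$ be the corresponding functions. Take cut-off functions $\chi_k$ supported in $B(z_k,\tau/2)$ and equal to $1$ on $B(z_k,\tau/4)$, with $|\nabla^i\chi_k|\lesssim\tau^{-i}$. By the Schwarz inequality,
\[
H_{\chi_k^2e^{\phi_k}}\ge\chi_k^2e^{\phi_k}H_{\phi_k}-C\tau^{-2}I .
\]
The sum $\Psi=\sum\chi_k^2e^{\phi_k}$ takes values in $[0,C_0]$, where $C_0$ depends only on $n$. Fix $A=e^{C_0+2}$ and put $\Theta=\Psi+\theta_\delta$. By \eqref{theta}, $\tr_qH_\Theta\ge\tau^{-2}$ on $\{d\le A\delta\}$ for small $\delta$. Moreover $\Theta\le-2$ where $d\ge A\delta$, and $\Theta\ge-1$ where $d\le\delta$. So $\psi_\delta=c\max(\Theta+2,0)^3$ has the required properties. Lemma~\ref{wt} gives \eqref{strip}.
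\end{proof}

\begin{proof}[Proof of Theorem~\ref{sub}(1)]
Let $0<\eps<1/T<1/T_q$. Summing \eqref{strip} over dyadic $\delta$ gives $\|d^{-\eps}u\|^2\lesssim Q(u)$. Interior estimates for $\ov\nabla$ on Whitney cubes give
\[
\|d^{1-\eps}\nabla u\|^2\lesssim\|d^{-\eps}u\|^2+\|\ov\nabla u\|^2\lesssim Q(u).
\]
The estimate follows from the standard inequality $\|u\|_\eps\lesssim\|d^{1-\eps}\nabla u\|+\|u\|$ (compare \cite{St97}). The other assertions follow from Catlin's bounds $\eps\le1/T_q$ and $\eps\le1/D_q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sub}(2)]
Let $T<T_q$ and fix $K>T/\kappa$. Take cells of size $\tau\to0$ as in Lemma~\ref{cells}(1), with $2K$ derivatives. We may assume that their centers $p$ converge to $z_0\in b\Omega$. Let $z_0+S$ be the plane in the hypothesis. For a large $k>T$, write the Taylor polynomial of degree $k$ of $r(p+z)$ as
\[
r(p)+2\Re h_p(z)+|f_p(z)|^2-|g_p(z)|^2 .
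\]
Here $h_p,f_p,g_p$ are holomorphic polynomial maps that vanish at $0$ and depend continuously on $p$. We apply \cite[Theorems~2.7 and~5.3]{DA82} to the pseudoconvex slice $b\Omega\cap(z_0+S)$. They show that, for every unitary $U$, the components of $(h_{z_0},f_{z_0}-Ug_{z_0})$ generate an ideal of colength at most $(\Delta/2)^{n-q}$ in $\mathcal O_{S,0}$.

Let $F$ and $G$ be the matrices whose columns are the Taylor coefficients of order at most $K$ of $f_p(\Phi-p)$ and $g_p(\Phi-p)$. The bound on $r\circ\Phi$ shows that the corresponding coefficients of $h_p(\Phi-p)$ are $O(\tau^T)$, and that $F^*F-G^*G=O(\tau^T)$. In Schatten norms, the Powers--St\o rmer inequality gives
\begin{align*}
\min_U\|F-UG\|_2^2&=\|F\|_2^2+\|G\|_2^2-2\big\||G||F|\big\|_1\\
&\le\big\||F|-|G|\big\|_2^2\le\|F^*F-G^*G\|_1 .
\end{align*}
So, for a suitable unitary $U$, the map $Y=(h_p,f_p-Ug_p)$ satisfies $Y(\Phi(\zeta)-p)=O(\tau^{T/2})$ for $|\zeta|<\tau^\kappa$. The condition $\Phi(\zeta)-p\in S$ consists of $q-1$ equations. It therefore holds on an irreducible subvariety of this ball that contains $0$ and has positive dimension. Hence $Y=O(\tau^{T/2})$ on a connected subset of $S$ that contains $0$, shrinks to $0$, and has diameter at least $\tau^{1+\kappa}$.

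Along a subsequence, $Y|_S$ converges to a map $Y_0$ whose ideal has colength $\mu\le(\Delta/2)^{n-q}$. Regard the coefficients of $Y$ as parameters. By the Weierstrass preparation theorem, the ring of germs in $(z,Y)$ at $(0,Y_0)$, modulo the components of $Y(z)$, is generated by $\mu$ elements over the ring of germs in $Y$. By the Cayley--Hamilton theorem, for each coordinate $z_a$ on $S$ there is a monic polynomial $P_a(\cdot\,;Y)$ of degree $\mu$ with $|P_a(z_a;Y)|\le C|Y(z)|$ near $(0,Y_0)$. So on our connected set, $z_a$ stays within $C\tau^{T/(2\mu)}$ of a set of $\mu$ points. Thus $\tau^{1+\kappa}\lesssim\tau^{T/(2\mu)}$, and $T\le2(1+\kappa)(\Delta/2)^{n-q}$. Let $\kappa\to0$ and $T\to T_q$.
\end{proof}

The weights also bound the size of the set where the Levi form is small. Let $V_q(x)$ be the area of $\{z\in b\Omega:\ell_q(z)\le x\}$.

\begin{lemma}\label{area}
If $T>T_q$, then $V_q(x)\le Cx^{1/(T-2)}$ for $0<x\le1$.
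\end{lemma}

\begin{proof}
Let $z_0\in b\Omega$ and $R=C_1\delta^{1/T}$. On the set $\{-\delta\le r\le0,\ |z-z_0|\le R\}$ consider
\[
\psi_\delta-8\big(r/\delta+\tfrac12\big)^2-2|z-z_0|^2/R^2 .
\]
This function is at most $-1$ on the boundary of the set, and it exceeds $-1$ at $z_0-\delta\nu/2$. So it has an interior maximum $z$. Take the trace of its Hessian over the complex tangential $q$-plane that realizes $\ell_q(\pi(z))$. We find
\[
c\delta^{-2/T}\le8\ell_q(\pi(z))/\delta+C+2qR^{-2}.
\]
For large $C_1$ it follows that $\ell_q(\pi(z))\ge c\delta^{1-2/T}$. Thus, for small $x$, the set $\{\ell_q\le2x\}$ contains no boundary ball of radius $R_x=Cx^{1/(T-2)}$.

In local coordinates and an orthonormal frame, the Levi form is a smooth matrix function on a cube in $\mathbb R^{2n-1}$. Divide the cube into cubes of side $s\approx x^\kappa$. On each of them, replace the matrix by a Taylor polynomial $M$, of degree depending only on $\kappa$, with error at most $x/(2q)$. The part of the small cube where $\tr_qM\le3x/2$ lies between $\{\ell_q\le x\}$ and $\{\ell_q\le2x\}$. It is semialgebraic of bounded complexity, so its boundary lies in a real algebraic hypersurface of bounded degree. Each of its points is within $CR_x$ of that hypersurface. By Wongkew's bound for the volume of tubes \cite{Wo}, its volume is at most $CR_xs^{2n-2}$. Summing, $V_q(x)\le Cx^{1/(T-2)-\kappa}$. Since $T>T_q$ and $\kappa$ are arbitrary, the lemma follows.
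\end{proof}

\section{Estimates on the spectral projection}\label{count}

In this section $T_q<\infty$, so $\square_q,\dots,\square_n$ have compact resolvents. Let $E$ be the orthogonal projection onto the span of the $\dbar$-closed eigenforms of $\square_q$ with eigenvalue at most $\lambda$. Let $\NN_q'(\lambda)$ be its rank. The operator $\dbar$ maps the $\dbar^*$-closed eigenforms bijectively onto the $\dbar$-closed ones of the next degree. Also, $\square_n$ is a multiple of the Dirichlet Laplacian. Hence
\begin{equation}\label{hodge}
\NN_q=\NN'_q+\NN'_{q+1},\qquad \NN'_n(\lambda)\lesssim\lambda^n .
\end{equation}
The next lemma is modelled on \cite{Be}.

\begin{lemma}\label{morrey}
For every ball $B$ of radius $s$ and every $u$ in the range of $E$,
\[
\int_{\Omega\cap B}|u|^2\le C(\lambda s^2)^{q-\kappa}\|u\|^2 .
\]
\end{lemma}

\begin{proof}
Let $z_0$ be the center of $B$ and $\rho^2=|z-z_0|^2+s^2$. Let $M(\gamma)$ be the maximum of $\int\rho^{-2\gamma}|u|^2$ over unit vectors $u$ in the range of $E$.

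For $0<\gamma<1$, put $\psi=\chi(\lambda\rho^2)(\lambda\rho^2)^{1-\gamma}$, where $\chi$ is a cut-off function equal to $1$ on $[0,1]$. Then $\psi$ is uniformly bounded and $H_\psi\ge(c\lambda^{1-\gamma}\rho^{-2\gamma}-C\lambda)I$. Lemma~\ref{wt} gives $M(\gamma)\le C\lambda^\gamma$.

For $0<\gamma<q-1$, put $a=\rho^{-2\gamma}$. Then $\tr_q(-H_a)\ge\gamma(q-1-\gamma)\rho^{-2\gamma-2}$. Since $\dbar u=0$, formula \eqref{KM} gives
\[
-\int H_a(u,u)\le\int a|\dbar^*u|^2-2\Re(\partial a\lrcorner u,\dbar^*u)\le2\Re(au,\square_qu).
\]
The form $\lambda^{-1}\square_qu$ also lies in the unit ball of the range of $E$. Hence $M(\gamma+1)\le C\lambda M(\gamma)$. Starting from $\gamma=1-\kappa$, we reach $M(q-\kappa)\le C\lambda^{q-\kappa}$.
\end{proof}

\begin{proposition}\label{bound}
For $T>T_q$, $\kappa>0$ and large $\lambda$,
\[
\NN'_q(\lambda)\le C\lambda^{n+\kappa}\Big(1+\sup_{\lambda^{1-T/2}\le x\le1}x^{q-n}V_q(x)\Big).
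\]
\end{proposition}

\begin{proof}
Let $\delta=c\lambda^{-T/2}$ with $c$ small, and let $u$ be a unit vector in the range of $E$. By \eqref{strip}, $\int_{d<\delta}|u|^2\le1/4$. By \eqref{theta} and Lemma~\ref{wt}, $\int\ell_q(\delta+d)^{-1}|u|^2\le C\lambda\log\lambda$. So $u$ has at least half of its mass on
\[
G=\{z\in\Omega: d\ge\delta,\ \ell_q\le\lambda^{1+\kappa}d\}.
\]
If $u_1,\dots,u_N$ is an orthonormal basis of the range of $E$, then $N\le2\sum_k\int_G|u_k|^2$.

Split $G$ into $O(\log\lambda)$ sets $G_t=G\cap\{t\le d<2t\}$, where $t=2^j\delta$. Cover $G_t$ by balls $B$ of radius $s=\min(\sqrt t,\lambda^{-1/2-\kappa})$ whose doubles have bounded overlap. Let $\Pi$ be the Bergman projection of the pseudoconvex set $\Omega\cap2B$, acting on coefficients. By H\"ormander's estimate,
\[
\|u_k-\Pi u_k\|^2_{\Omega\cap2B}\le Cs^2\|\ov\nabla u_k\|^2_{\Omega\cap2B}.
\]
The sum of these errors over $k$, $B$ and $t$ is at most $CN\lambda^{-2\kappa}\log\lambda$, and can be absorbed.

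Each point of $G_t\cap B$ is the center of a polydisc in $\Omega\cap2B$ with $n-1$ radii $cs$ and one radius $c\min(t,s)$. So the Bergman kernel of $\Omega\cap2B$ on the diagonal is at most $Cs^{2-2n}\min(t,s)^{-2}$ there. Its integral over $G_t\cap B$ is a constant times $\|1_{G_t\cap B}\Pi\|_2^2$. Moreover,
\[
\sum_k\int_{G_t\cap B}|\Pi u_k|^2\le\|1_{G_t\cap B}\Pi\|_2^2\,\|1_{2B}E\|^2 .
\]
Lemma~\ref{morrey} now gives
\[
N\le C\sum_t\operatorname{vol}(G_t)\,(\lambda s^2)^{q-\kappa}s^{2-2n}\min(t,s)^{-2}.
\]
For $t\ge\lambda^{-1-2\kappa}$ we use $\operatorname{vol}(G_t)\lesssim t$, and each term is $O(\lambda^{n+2n\kappa})$. For smaller $t$ we have $s^2=t$ and $\operatorname{vol}(G_t)\lesssim tV_q(x)$, where $x=2\lambda^{1+\kappa}t\in[\lambda^{1-T/2},1]$. Each such term is at most
\[
C\lambda^n(\lambda t)^{q-n-\kappa}V_q(x)\le C\lambda^{n+C'\kappa}x^{q-n}V_q(x),
\]
with $C'$ depending only on $n$ and $T$. Since $\kappa$ is arbitrary, the proposition follows.
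\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
By Lemma~\ref{area}, the supremum in Proposition~\ref{bound} is at most $C\max\{1,\lambda^{(n-q)(T/2-1)-1/2}\}$. Letting $T\to T_q$ and $\kappa\to0$ gives the asserted bound for $\NN_q'$. Since $2\le T_{q+1}\le T_q$, the bound for $\NN'_{q+1}$ is no larger. We conclude by \eqref{hodge}.
\end{proof}

\section{Hearing the finite type condition}\label{hear}

We shall use the following standard fact.

\smallskip
\noindent$(*)$\quad \emph{If $v$ is real and smooth on a ball $B\subset\C^q$ centered at $0$, and $|\partial\dbar v|\le\eta$, then there is a holomorphic $F$ on $\frac12B$ with $F(0)=v(0)$, $|v-\Re F|\le C\eta$ and $|F|\le C(\eta+\sup|v|)$.}
\smallskip

It follows from the Poincar\'e lemma, the sup-norm estimate for $\dbar$ on a smaller ball, and the Borel--Carath\'eodory inequality.

Let $6\le T<T_q$. Take a $q$-cell $\Phi$ of small size $\tau$ with $\|r\circ\Phi\|_{C^2(|\zeta|\le1/2)}\le\delta:=\tau^T$. Choose unitary affine coordinates $z=(z',z'')\in\C^q\times\C^{n-q}$ in which $\Phi(\zeta)=\tau(\zeta,g(\zeta))$. The $z'$-derivatives of $r$ at $0$ are $O(\delta/\tau)$. After a rotation in $z''$, we may thus assume that $r_{z_n}(0)$ is real and close to $1/2$. Let $e_n$ be the last basis vector.

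\begin{lemma}\label{slide}
For each real $t$ with $|t|\le\sqrt\delta/\tau$ there is a holomorphic function $w_t=O(\tau^2)$ on $|\zeta|<1/16$ such that $\Im w_t(0)=t$ and
\[
-C\delta\le r(\Phi(\zeta)+w_t(\zeta)e_n)\le-\delta .
\]
\end{lemma}

\begin{proof}
Let $\rho(\zeta,w)=r(\Phi(\zeta)+we_n)$. A derivative of $\rho$ is $O(\tau)$ if it involves $\zeta$ or $\bar\zeta$, and $O(\tau^2)$ if it involves both. Let $X$ be a constant unit $(1,0)$-vector in the $\zeta$ variables, and put
\[
\mathcal L=\rho_{X\bar X}-2\Re\frac{\rho_{w\bar X}\rho_X}{\rho_w}+\rho_{w\bar w}\frac{|\rho_X|^2}{|\rho_w|^2}.
\]
By pseudoconvexity, $\mathcal L\ge0$ where $\rho=0$. All $w,\bar w$-derivatives of $\mathcal L$ are $O(\tau^2)$, and $\mathcal L(\zeta,0)=O(\delta)$.

For fixed $\zeta$, the curve $\{w:\rho=0\}$ passes within $O(\delta)$ of $0$. Along this curve $\mathcal L$ is nonnegative and has second derivative $O(\tau^2)$. So its first derivative at the point nearest to $0$ is $O(\tau\sqrt\delta)$. The curve is tangent to the field $\Im(\rho_w^{-1}\partial_w)$. Hence $\Im(\mathcal L_w/\rho_w)=O(\tau\sqrt\delta)$ at $w=0$. At $w=0$ we also have $\rho_X=O(\delta)$, so differentiation gives
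\[
\mathcal L_w/\rho_w=(\log\rho_w)_{X\bar X}-|\rho_{w\bar X}/\rho_w|^2+O(\delta).
\]
Therefore $\vartheta(\zeta)=\arg\rho_w(\zeta,0)$ satisfies $\partial\dbar\vartheta=O(\tau\sqrt\delta)$. Also $\vartheta(0)=0$ and $\vartheta=O(\tau)$. By $(*)$ there is a holomorphic $F=O(\tau)$ on $|\zeta|<1/4$ with $F(0)=0$ and $\vartheta-\Re F=O(\tau\sqrt\delta)$.

On $|\zeta|<1/8$, the function $\tilde\rho(\zeta,w)=\rho(\zeta,e^{-iF(\zeta)}w)$ obeys the same derivative bounds as $\rho$. In addition, $\tilde\rho_w(\zeta,0)=a(\zeta)+O(\tau\sqrt\delta)$, where $a=\Re\tilde\rho_w(\cdot,0)$ is close to $1/2$. For $|t|\le\sqrt\delta/\tau$, Taylor's formula gives
\[
\tilde\rho(\zeta,it)=t^2R_t(\zeta)+O(\delta),
\]
where $R_t=O(1)$, $\nabla R_t=O(\tau)$ and $\partial\dbar R_t=O(\tau^2)$. So $\partial\dbar(R_t/2a)=O(\tau^2)$. By $(*)$ there is a holomorphic $G_t=O(1)$ with $G_t(0)$ real and $R_t-2a\Re G_t=O(\tau^2)$. Since $T\ge6$, we have $|t|\le\tau^2$, and
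\[
\tilde\rho(\zeta,it-t^2G_t)=O(\delta+t^2\tau^2+|t|^3)=O(\delta).
\]
Take $w_t=e^{-iF}(it-t^2G_t-A\delta)$ with a large constant $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Comparison with the Dirichlet Laplacian gives $\NN_q(\lambda)\gtrsim\lambda^n$. As $n\ge2$, we may assume $T_q>6$, and we keep the notation above. Let $B$ be a large constant and $N=\lfloor(B\tau\sqrt\delta)^{-1}\rfloor$. For $t=kB\delta$, $1\le k\le N$, Lemma~\ref{slide} gives graphs $z''=g_k(z')$ over $|z'|<\tau/20$. They have bounded slope and lie in $\{z\in\Omega: d\ge\delta\}$. Their centers $p_k=\xi_ke_n$ satisfy $d(p_k)\le C\delta$ and $\Im\xi_k=kB\delta$.

\emph{Step 1: closed forms.} Choose $C_1$ so that $r((\xi_k+C_1\delta)e_n)\ge\delta$ for all $k$. The functions $(C_1\delta)^2(z_n-\xi_k-C_1\delta)^{-2}$ are uniformly bounded on the intersection of $\Omega$ with the $z_n$-axis. By the Ohsawa--Takegoshi theorem \cite{OT}, they extend to holomorphic functions $h_k$ on $\Omega$ with $\|h_k\|\le C$. We have $h_k(p_k)=1$ and $|h_k(p_l)|\le C_1^2B^{-2}|k-l|^{-2}$ for $l\ne k$. For large $B$, the matrix $(h_k(p_l))$ is within $1/2$ of the identity in operator norm.

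Let $\chi\ge0$ be a cut-off function supported in $[-1/2,1/2]$ and equal to $1$ near $0$. Put $\Gamma_l(z)=z''-g_l(z')\in\C^{n-q}$ and
\begin{align*}
u_k&=\chi(40|z'|/\tau)\,h_k\,d\bar z_1\wedge\dots\wedge d\bar z_q,\\
\gamma_l&=\chi(|\Gamma_l|/\delta)\,d\ov\Gamma_{l,1}\wedge\dots\wedge d\ov\Gamma_{l,n-q}\wedge dz_1\wedge\dots\wedge dz_n .
\end{align*}
The form $u_k$ is $\dbar$-closed on $\Omega$. The form $\gamma_l$ is bounded and $\dbar$-closed on $\{|z'|<\tau/20\}$, and it vanishes outside $\Omega$. Let $I_l(u)=\int_{|z'|<\tau/20}u\wedge\gamma_l$. Then $|I_l(u)|\le C\|u\|$. By the mean value property,
\begin{equation}\label{pair}
I_l(u_k)=c_1\tau^{2q}\delta^{2(n-q)}h_k(p_l),\qquad c_1\ne0 .
\end{equation}
By Stokes' theorem, $I_l(\dbar v)=0$ whenever $v\in\dom\dbar$ is supported in $\{|z'|\le\tau/40\}$.

\emph{Step 2: finite propagation.} The operator $\mathcal D=\dbar+\dbar^*$ is self-adjoint on forms of all degrees, and $\mathcal D^2=\square$. Multiplication by a real Lipschitz function $\phi$ preserves its domain, and $\|[\mathcal D,\phi]\|\le\operatorname{Lip}\phi$. Differentiating in $t$ gives
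\[
\|e^\phi e^{it\mathcal D}u\|\le e^{|t|\operatorname{Lip}\phi}\|e^\phi u\| .
\]
Taking for $\phi$ large multiples of the distance to the support of $u$, we see that $e^{it\mathcal D}$ enlarges supports by at most $|t|$. Since $u_k$ is closed, $\sin(t\mathcal D)u_k=\dbar^*\,\square^{-1/2}\sin(t\square^{1/2})u_k$ is a $\dbar^*$-closed $(0,q-1)$-form. Hence
\[
u_k-\cos(t\mathcal D)u_k=\dbar\int_0^t\sin(t'\mathcal D)u_k\,dt' .
\]
For $|t|\le\tau/80$ the integral is supported in $\{|z'|\le\tau/40\}$. So $I_l(\cos(t\mathcal D)u_k)=I_l(u_k)$. Average over $t$ against a multiple of $\chi(40t/\tau)$. We obtain an even Schwartz function $\varphi$, independent of $\tau$, with
\begin{equation}\label{homot}
I_l\big(\varphi(\tau\square_q^{1/2})u_k\big)=I_l(u_k).
\end{equation}

\emph{Step 3: counting.} Let $\lambda=\tau^{-2-2\kappa}$, and let $E_\lambda$ be the spectral projection of $\square_q$ for $[0,\lambda]$. The norm of $(I-E_\lambda)\varphi(\tau\square_q^{1/2})$ is smaller than any power of $\tau$ as $\tau\to0$. Since $N\le\delta^{-1}$, \eqref{pair} and \eqref{homot} show that the $N\times N$ matrix with entries $I_l(E_\lambda\varphi(\tau\square_q^{1/2})u_k)$ is invertible for small $\tau$. Therefore
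\[
\NN_q(\lambda)\ge N\gtrsim\tau^{-(T+2)/2}=\lambda^{(T+2)/(4+4\kappa)}
\]
along a sequence $\lambda\to\infty$. Letting $\kappa\to0$ and $T\to T_q$ gives $a_q\ge(T_q+2)/4$. The last assertion follows from $D_q\le T_q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The bounds \eqref{range} are Theorems~\ref{upper} and~\ref{lower}. They show that $\NN_q$ has at most polynomial growth if and only if $T_q<\infty$. If $T_q<\infty$, then $D_q<\infty$ by Theorem~\ref{sub}(1). If $D_q<\infty$, then a subelliptic estimate holds and $T_q<\infty$, by Catlin's two theorems. (For $q=1$ one may use Theorem~\ref{sub}(2) instead.) The extremal domains are constructed in the next section.
\end{proof}

\section{Sharpness of the exponents}\label{examples}

Fix $m\ge2$. Both examples have a plurisubharmonic defining function $\rho$ such that
\[
H_\rho(X)\ge c\sum_{j\in I}|\Re z_j|^{2m-2}|X_j|^2
\]
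near $\ov\Omega$, for some set $I$ of $n-q+1$ indices. This implies $T_q\le2m$. Indeed, the tangent plane at the center of a $q$-cell contains a nonzero vector whose components outside $I$ vanish. For the corresponding disc $\gamma$ in the cell, some $\gamma_j$ with $j\in I$ has $|\gamma_j'(0)|\gtrsim\tau$. So $\gamma_j(\{|t|<1/2\})$ contains a disc of radius $c\tau$, and
\[
\sup|\rho\circ\gamma|\gtrsim\int_{|t|<1/2}\Delta(\rho\circ\gamma)\gtrsim\tau^{2m}.
\]
In both examples a $q$-plane has contact of order $2m$ with $b\Omega$. Hence $D_q=T_q=2m$.

\subsection*{The lower bound}
For $(z,w)\in\C^{n-1}\times\C$, let
\[
\rho=|w|^2-1+|z|^{2m}+|z|^2|w-1|^2 .
\]
Then $\Omega=\{\rho<0\}$ is a smooth bounded pseudoconvex domain, and $\rho=|z|^{2m}$ on $\{w=1\}$. We have
\[
H_\rho(X,Y)\approx|Y|^2+(|z|^{2m-2}+|w-1|^2)|X|^2 .
\]
Near $(0,1)$, complex tangent vectors satisfy $|Y|\lesssim(|z|^{2m-1}+|z||w-1|^2)|X|$. So all Levi eigenvalues are comparable to $|z|^{2m-2}+|w-1|^2$, and $V_{n-1}(x)\lesssim x^{1/2+(n-1)/(m-1)}$. Proposition~\ref{bound} and \eqref{hodge} give $a_{n-1}\le\max\{n,(m+1)/2\}$.

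Choose finitely many smooth $(0,n-1)$-forms $\sigma_i\in\dom\dbar^*$ with no common zero on $\ov\Omega$. For a smooth $(0,q)$-form $u\in\dom Q$, formula \eqref{KM} with $a=1$ and the bound $\ell_{n-1}\lesssim\ell_q$ give
\[
\sum_{J,i}Q(u_J\sigma_i)\lesssim Q(u),\qquad \sum_{J,i}\|u_J\sigma_i\|^2\approx\|u\|^2 .
\]
By the min-max principle, $\NN_q(\lambda)\le C\NN_{n-1}(C\lambda)$. Thus $a_q=\max\{n,(2m+2)/4\}$ for every $q$.

\subsection*{The upper bound}
Let $\omega\not\equiv0$ be a smooth, even, convex function on $\mathbb R$ that vanishes on $[-1,1]$. For $(z,v)\in\C^q\times\C^{n-q}$ and $z_1=x+iy$, let
\[
\rho=|v|^2-1+x^{2m}+\omega(y)+\sum_{j=2}^q\omega(|z_j|).
\]
Then $\Omega=\{\rho<0\}$ is a smooth bounded convex domain, and $\rho=x^{2m}$ near $z=0$ on any plane $v=v_0$ with $|v_0|=1$. Let $R\subset\C^q$ be the box on which $|x|<\lambda^{-1/2}$ and the other real coordinates lie in $(-1/2,1/2)$. Over $R$, the fields
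\[
L_1=\partial_{z_1}-\frac{mx^{2m-1}}{1-x^{2m}}\sum_jv_j\partial_{v_j},\qquad L_j=\partial_{z_j}\quad(2\le j\le q)
\]
are tangent to $b\Omega$. Let $\sigma$ be the $(0,q)$-form with the same coefficients as $L_1\wedge\dots\wedge L_q$. It satisfies the boundary condition for $\dbar^*$, $|\sigma|\approx1$, and $H_\rho(\sigma,\sigma)\lesssim x^{2m-2}\le\lambda^{1-m}$.

Consider the functions $f=\sum_{|\alpha|\le\lambda^m}f_\alpha(z)v^\alpha$, where each $f_\alpha$ lies in the span of the Dirichlet eigenfunctions of $R$ with eigenvalue at most $10\lambda$, extended by zero. They form a space of dimension $\gtrsim\lambda^{q-1/2+m(n-q)}$. The fibers of $\Omega$ over $R$ are balls of radius $1-O(\lambda^{-m})$. The monomials $v^\alpha$ are orthogonal on these balls and on their boundaries, and their norms are comparable to those on the unit ball and sphere. Hence $\|\dbar f\|^2\lesssim\lambda\|f\|^2$ and $\int_{b\Omega}|f|^2\lesssim\lambda^m\|f\|^2$. By \eqref{KM}, $Q(f\sigma)\lesssim\lambda\|f\sigma\|^2$. So $\NN_q(C\lambda)\gtrsim\lambda^{q-1/2+m(n-q)}$, and $a_q$ equals the upper bound in \eqref{range}. This completes the proof of Theorem~\ref{main}.

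\end{document}
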